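\documentclass[reqno,centertags,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{propos}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defin}[lem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\sh}[1]{^{[#1]}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title{Absolutely continuous spectrum and level rigidity for the multi-dimensional Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

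\begin{abstract}
We show that the spectral type of the Anderson model on $\Z^d$ governs the size of its eigenvalue fluctuations. Restrict the operator to a cube of side $L$, and count its eigenvalues in a window of width $L^{-1}\ll\eta\ll1$. At almost every energy of the absolutely continuous spectrum, the ratio of the variance of this number to its mean tends to zero. Conversely, a vanishing ratio excludes point spectrum, and a Dini condition on the ratio forces purely absolutely continuous spectrum. The results hold in every dimension and at every disorder strength, for the uniform distribution and for every smooth positive density on an interval. They rest on a Mourre estimate whose conjugate operator acts on the random potential alone.
\end{abstract}

\section{Introduction}

We study how the spectral type of the Anderson model is reflected in the fluctuations of its finite volume eigenvalues. Let $d\ge1$, and let $H$ act on $\ell^2(\Z^d)$ by
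$$(H\psi)(x)=\sum_{y\sim x}\psi(y)+v_x\psi(x),$$
where the sum runs over nearest neighbors and the $v_x$ are iid. Throughout, their law has a density $\rho$ which is supported on a compact interval, and is smooth and strictly positive on that closed interval. The main example is the uniform distribution on $[-\lambda,\lambda]$, for any $\lambda>0$.

Let $\mu$ be the spectral measure of $H$ at $\delta_0$, and let $G(z)=\int(y-z)^{-1}d\mu(y)$. The averaged measure $\E\mu$ has a bounded density $n(E)$, the \emph{density of states}, which is positive almost everywhere on the spectrum \cite{AW,HM}. Let $H_L$ be the restriction of $H$ to $\Lambda_L=[-L,L]^d\cap\Z^d$, and let $N_L(E,\eta)$ be the number of eigenvalues of $H_L$ in $[E-\eta,E+\eta]$. We measure its fluctuations by
$$\chi(E,\eta)=\limsup_{L\to\infty}\frac{\Var N_L(E,\eta)}{2\eta\,|\Lambda_L|}.$$

The limit of $\chi(E,\eta)/n(E)$ as $\eta\to0$ is called the \emph{level compressibility}. It equals $1$ for a Poisson process, and Poisson statistics do hold under exponential localization \cite{Mol,Minami,GK}. For extended states, Altshuler and Shklovskii \cite{AS} predicted that level repulsion makes the spectrum rigid, so that the compressibility is $0$. This contrast is a standard diagnostic of the Anderson transition \cite{CKL}. It is one form of the expected link between eigenvalue fluctuations and continuity of spectral measures, which motivated the work of Grinshpon and White \cite{GW}.

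Our main result is that absolute continuity alone implies rigidity.

\begin{thm}\label{main_thm}
Let $I\subset\R$ be a Borel set on which the spectrum of $H$ is almost surely purely absolutely continuous. Then for almost every $E\in I$, and every sequence $\eta_L\to0$ with $L\eta_L\to\infty$,
\begin{equation}\label{main_eq}
\frac{\E N_L(E,\eta_L)}{2\eta_L|\Lambda_L|}\longrightarrow n(E),\qquad
\frac{\Var N_L(E,\eta_L)}{2\eta_L|\Lambda_L|}\longrightarrow0 .
\end{equation}
\end{thm}

By a theorem of Jak\v si\'c and Last \cite{JL}, $I$ may be taken to be the whole essential support of the absolutely continuous spectrum. Our second result characterizes rigidity in terms of $\mu$, and recovers absolute continuity from the eigenvalue counts.

\begin{thm}\label{converse_thm}
Let $I$ be an open interval.
\begin{enumerate}
\item As $\eta\to0$, we have $\chi(\cdot,\eta)\to0$ in $L^1_{\rm loc}(I)$ if and only if $\eta\,\E|G'(\cdot+i\eta)|\to0$ in $L^1_{\rm loc}(I)$.
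\item If these conditions hold, then almost surely $\mu$ vanishes on every subset of $I$ of packing dimension less than $1$. In particular, $H$ has no eigenvalues in $I$.
\item If $\int_I\int_0^1\chi(E,\eta)\,\frac{d\eta}{\eta}\,dE<\infty$, then the spectrum of $H$ in $I$ is almost surely purely absolutely continuous.
\end{enumerate}
\end{thm}

A recent preprint of OpenAI \cite[Theorem 1.1 and Corollary 1.2]{O1} treats the uniform distribution on $[-\lambda,\lambda]$, for $d\ge3$ and sufficiently small fixed $\lambda$. It states that the spectrum contains an open interval $I_{ac}$ on which it is purely absolutely continuous, and an open interval $I_{pp}$ on which it is pure point. Granting this result, which we use nowhere else, Theorems \ref{main_thm} and \ref{converse_thm} give a transition in the level statistics of a single operator.

\begin{cor}
For this model, $\Var N_L(E,\eta_L)/\E N_L(E,\eta_L)\to0$ for almost every $E\in I_{ac}$ whenever $L^{-1}\ll\eta_L\ll1$, whereas $\limsup_{\eta\to0}\int_{I_{pp}}\chi(E,\eta)\,dE>0$.
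\end{cor}

The main step is the following bound for linear statistics, which assumes nothing about the spectral type. Here $\E_x$ is the expectation over $v_x$ alone.

\begin{thm}\label{var_thm}
For every $p\in\N$ there is a constant $C$ with the following property. Let $T\ge1$ and $f(y)=\int e^{ity}d\sigma(t)$, where $\sigma$ is a complex measure on $[T,4T]$. Then for all $L\ge C$,
\begin{equation}\label{var_eq}
\Var\Tr f(H_L)\le\frac CT\sum_{x\in\Lambda_L}\E\Big[\big(\E_x|f'(H_L)_{xx}|\big)^2\Big]+C\,T^{-p}\|\sigma\|^2|\Lambda_L| .
\end{equation}
\end{thm}

Without the factor $1/T$, this is the Efron--Stein inequality. Thus (\ref{var_eq}) is a superconcentration statement in the sense of \cite{Ch}. Taking $\sigma$ to be a point mass gives
$$\Var\Tr e^{itH_L}\le C\,t\sum_{x\in\Lambda_L}\E\big|(e^{itH_L})_{xx}\big|^2+Ct^{-p}|\Lambda_L|,\qquad t\ge1 .$$
This is the upper half of the semiclassical rule of Argaman, Imry and Smilansky \cite{AIS}, by which the form factor is proportional to time multiplied by the return probability.

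Earlier rigorous work on fluctuations for this model mostly concerns the macroscopic scale or the localized regime. Grinshpon and White \cite{GW} proved a central limit theorem for polynomial linear statistics in every dimension, and Dolai \cite{Dolai} extended it to $C^1$ test functions. These theorems do not distinguish between spectral types. Under exponential localization, Germinet and Klopp \cite{GK} and Grinshpon \cite{G} studied shrinking windows, where the fluctuations have Poisson size. Von Soosten and Warzel \cite{SW} proved general concentration bounds which are insensitive to the spectral type.

Rigidity is known in some related settings. Avila, Last and Simon \cite{ALS} derived it from absolutely continuous spectrum for ergodic Jacobi matrices in one dimension. Erd\H os and Knowles \cite{EK} proved the Altshuler--Shklovskii formulas for band matrices of growing width, and GOE statistics at weak disorder on random regular graphs are the subject of the preprint \cite{O2}. On the other hand, finite regular trees have Poisson statistics even when the infinite tree has absolutely continuous spectrum \cite{canopy}. We know of no earlier result in the literature which derives sub-Poisson fluctuations from the spectral type on $\Z^d$, $d\ge2$. We do not obtain Wigner--Dyson statistics, since Theorem \ref{main_thm} does not reach the level spacing $L^{-d}$.

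Our proof uses Mourre's positive commutator method \cite{Mourre} on the space $L^2(\PP)\otimes\ell^2$. Duerinckx and Shirley \cite{DS} previously used Mourre theory on the probability space, at weak coupling and on kinetic time scales. The derivative $\sum_x\partial/\partial v_x$ has commutator $1$ with $H$, but its flow does not preserve $\PP$. We therefore raise the potential only locally, and close each piece of the flow into a loop by a jump. On a large block, the gain from the flow is a volume term, while Green's identity turns the cost of the jump into a surface term. This produces an operator $A$ on $L^2(\PP)$ which annihilates constants and has a positive commutator with $H$. A propagation estimate then shows that $\Tr f(H_L)$ essentially lies in the spectral subspace $\{A\ge cT\}$, which is the source of the factor $1/T$.

Section 2 defines the loops and their operators, and Section 3 proves the commutator estimate. In Section 4 we prove Theorem \ref{var_thm} and bound the number variance from above. In Section 5 we bound it from below, and the proofs of Theorems \ref{main_thm} and \ref{converse_thm} close that section. Section 6 is an appendix, which can be read on its own, and proves the abstract propagation estimate used in Section 4.

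\section{Definitions and preliminaries}

An affine change of the energy brings $H$ to the form $\gamma\Delta+V$, where $\Delta$ is the adjacency operator, $\gamma>0$, and $\rho$ is supported on $[-1,1]$. Put $E_0=2d\gamma+2$, so that $\|H\|\le E_0-1$. We write $\E_D$ for the expectation over $\{v_x\}_{x\in D}$, $\|F\|$ for the norm in $L^2(\PP)$, and $\sd F=\|F-\E F\|$. Constants never depend on $L$, $\eta$, $T$, or the parameter $\eps$ introduced below.

For $F\in C^1([-1,1]^{\Lambda_L})$, let
$$\V_xF=\int_{-1}^1\Big|\frac{\partial F}{\partial v_x}\Big|\,dv_x .$$
This is comparable to $\E_x|\partial F/\partial v_x|$. The Efron--Stein inequality gives
\begin{equation}\label{ES}
\|F-\E_DF\|^2\le\sum_{x\in D}\|\V_xF\|^2 .
\end{equation}
We also use spectral averaging \cite{AW}: $\int_\R g(H_L)_{xx}\,dv_x=\int_\R g$ for $g\ge0$, and likewise for $H$. It implies that $\E\im G\le C$, and that a fixed energy is almost surely not an eigenvalue. Since the derivative of $\Tr f(H_L)$ in $v_x$ is $f'(H_L)_{xx}$, we have
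\begin{equation}\label{V_bound}
\V_x\Tr f(H_L)\le\min\Big(\|f'\|_{L^1(\R)},\ 2\sup_{|y|\le E_0}|f'(y)|\Big).
\end{equation}

Until the end of Section 3 we fix $L$, and write $\Lambda$ and $H$ for $\Lambda_L$ and $H_L$. We use the coordinates
$$v_x=\tanh u_x,\qquad \partial_x=\partial/\partial u_x,\qquad b_x=\partial_xv_x=1-v_x^2 .$$
Note that $e^{-2|u_x|}\le b_x\le4e^{-2|u_x|}$. Let $r$ be the density of $u_x$. By our assumption on $\rho$, all derivatives of $\log r$ of positive order are bounded, and $(\log r)'(u)\to\mp2$ as $u\to\pm\infty$.

Given $S\subset\Lambda$, we write $F\sh\tau(u)=(\mathsf T_\tau F)(u)=F(u+\tau1_S)$ for the shift of the variables in $S$. Its adjoint in $L^2(\PP)$ is
$$\mathsf T_\tau^*F=J^S_\tau F\sh{-\tau},\qquad J^S_\tau=\prod_{x\in S}\frac{r(u_x-\tau)}{r(u_x)} .$$
For $x\in S$, the addition formula for $\tanh$ reads
\begin{equation}\label{tanh}
v_x\sh{s'}-v_x\sh s=\sinh(s'-s)\sqrt{b_x\sh s\,b_x\sh{s'}} .
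\end{equation}

Let $\eps>0$ be a parameter, always taken small enough in terms of all the constants. A smooth function $w>0$ of boundedly many variables $u_x$ is \emph{tempered} if $|\partial^\alpha w|\le C_\alpha w$ for every multi-index $\alpha$, uniformly in $\eps$ and $L$. Positive constants, $b_x$, $e^{\pm2u_x}$, $r(u_x)$ and $J^S_\tau$ are tempered. So are sums, products, reciprocals and shifts of tempered functions. A tempered function changes by a factor of at most $e^{C|\xi|}$ when its variables are shifted by $\xi$.

\begin{defin}\label{loop_def}
A \emph{loop} $\lambda=(D,S,s,s',a)$ consists of sets $S\subset D\subset\Lambda$ of bounded diameter with $|S|\ge2$, numbers $-2\le s<s'\le2$, and a tempered function $a$ of $\{u_x\}_{x\in D}$ such that
$$a\le\frac C{\eps+\sum_{x\in S}b_x} .$$
\end{defin}

In this section, constants may depend on the constants of the loop. For an operator $O$, write $\im O=(O-O^*)/2i$ and $\re O=(O+O^*)/2$. Put
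$$q=\int_s^{s'}\mathsf T_\tau^*a\,d\tau,\qquad Q=\im(\mathsf T_s^*\,a\,\mathsf T_{s'}),\qquad A^0_\lambda=\sum_{x\in S}\im(q\,\partial_x)-Q .$$
Here $q$ is a function, while $a$ acts by multiplication in the definition of $Q$. The number $\langle F,A^0_\lambda F\rangle$ is the expectation, with weight $2a$, of the signed area enclosed by the curve $\tau\mapsto F\sh\tau$, $s\le\tau\le s'$, and its chord. Since $\sum_{x\in S}\partial_x^*q=\mathsf T_{s'}^*a-\mathsf T_s^*a$, we have $A^0_\lambda1=0$.

In order to control higher commutators, we regularize $A^0_\lambda$. Let $h=\eps^2$. Rescale a fixed smooth even probability density to a density $j$ supported in $\{h/2\le|\xi|\le h\}$, and define
$$\M_xF(u)=\int j(\xi)F(u+\xi1_x)\,d\xi,\qquad
\nabla_xF(u)=\int j(\xi)\,\frac{F(u+\xi1_x)-F(u)}\xi\,d\xi .$$
Both are convolutions with smooth kernels, because $\int j(\xi)\xi^{-1}d\xi=0$. Let $\M=\prod_{x\in S}\M_x$. By Jensen's inequality, for tempered $w$,
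\begin{equation}\label{jensen}
\E\big[w\,|(\M F)\sh\tau|^2\big]\le(1+Ch)\,\E\big[w\,|F\sh\tau|^2\big].
\end{equation}
Let $\beta_x=(\eps+b_x)^{-1}$ and $P_x=\im(\beta_x\partial_x)$. By Definition \ref{loop_def}, there is a constant $c_\lambda$ such that $q\le\frac12c_\lambda\beta_x$ for all $x\in S$. Then $w_x=c_\lambda\beta_x-q$ is tempered and comparable to $\beta_x$.

\begin{defin}
The operator of the loop $\lambda$ is $A_\lambda=\widetilde A_\lambda-e\,\E_D-\E_D\,\bar e$, where
$$\widetilde A_\lambda=\sum_{x\in S}\big(c_\lambda P_x-\im(w_x\nabla_x)\big)-\M^*Q\M,\qquad e=\widetilde A_\lambda1 .$$
\end{defin}

The operator $A_\lambda$ acts only on the variables in $D$. All our operators preserve the space of smooth functions whose derivatives of all orders lie in $L^2(\PP)$, and we compute commutators on this space.

We regard both $A_\lambda$ and $H$ as operators on $L^2(\PP)\otimes\ell^2(\Lambda)$. For $\varphi$ in this space, put
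$$\|\varphi\|_D^2=\sum_{x\in D}\E|\varphi(x)|^2,\qquad g_S=\sum_{x\in S}b_x|\varphi(x)|^2 .$$
Given a loop, and writing $\widetilde\varphi=\M\varphi$, define
\begin{equation}\label{Gamma_def}
\Gamma(\tau)=\E\big[a\,g_S\sh\tau\big],\qquad
W=\E\Big[a\,\big\langle\widetilde\varphi\sh s,(H\sh{s'}-H\sh s)\,\widetilde\varphi\sh{s'}\big\rangle_{\ell^2}\Big].
\end{equation}
These measure the gain from the flow and the cost of the jump, respectively.

\begin{propos}\label{loop_prop}
For every loop $\lambda$:
\begin{enumerate}
\item $A_\lambda1=0$, and $|\langle F,A_\lambda F\rangle|\le C\sum_{x\in D}\|\V_xF\|^2$ for all $F\in C^1([-1,1]^\Lambda)$.
\item For $k\ge0$, any $k$-fold commutator of $A_\lambda'=A_\lambda-c_\lambda\sum_{x\in S}P_x$ with operators $P_y$ has norm at most $C_k\eps^{-3(k+1)}$.
\item $\|[A_\lambda,v_x]\|\le C$ for all $x$, and
\begin{equation}\label{flux}
\langle\varphi,i[A_\lambda,H]\varphi\rangle\ge\int_s^{s'}\Gamma(\tau)\,d\tau-|W|-C\eps\|\varphi\|_D^2 .
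\end{equation}
\item $|W|\le\sinh(s'-s)\sqrt{\Gamma(s)\Gamma(s')}+C\eps\|\varphi\|_D^2$.
\end{enumerate}
\end{propos}

\begin{proof}
With $r=r(u_x)$, we have $\partial_x^*=-r^{-1}\partial_xr$, $\nabla_x^*=-r^{-1}\nabla_xr$ and $\M_x^*=r^{-1}\M_xr$. Subtracting $A^0_\lambda1=0$ from $e$ gives
$$e=\frac i2\sum_{x\in S}(\partial_x^*-\nabla_x^*)w_x+(1-\M^*)Q1 .$$
The functions $w_x$ and $Q1$, and all their derivatives, are $O(1/\eps)$. By Taylor's formula, $e$ and all its derivatives are $O(h/\eps)=O(\eps)$. The function $e$ is purely imaginary, while $\E e=\langle1,\widetilde A_\lambda1\rangle$ is real. Hence $\E e=0$ and $A_\lambda1=0$.

Let $Y=F-\E_DF$ and $\mathcal D=\sum_{x\in D}\|\V_xF\|^2$. Then $\langle F,A_\lambda F\rangle=\langle Y,\widetilde A_\lambda Y\rangle$. For $x\in S$, the function $Y_x=\sup_{v_x}|Y|$ is at most $|\E_xY|+\V_xF$, so $\|Y_x\|^2\le4\mathcal D$ by (\ref{ES}). Since $\beta_xb_x\le1$, and $\nabla_xY$ is an average of small shifts of $\partial_xY$,
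$$\E_x\big[\beta_x|\partial_xY|\big]+\E_x\big[w_x|\nabla_xY|\big]\le C\,\V_xF .$$
The term indexed by $x$ in $\widetilde A_\lambda$ therefore contributes at most $C\E[Y_x\V_xF]\le C\mathcal D$. The term $\M^*Q\M$ contributes at most $C\E[a|Y|^2]$. For two distinct sites $x,y\in S$,
$$a|Y|^2\le C\Big(\frac{1_{b_x\le b_y}}{b_y}\,Y_x^2+\frac{1_{b_y\le b_x}}{b_x}\,Y_y^2\Big).$$
Since $\PP(b_x\le t)\le Ct$, integrating the first term over $v_x$ and the second over $v_y$ gives $\E[a|Y|^2]\le C\mathcal D$. This proves (1).

The $P_y$ are commuting first order differential operators. Their coefficients, and all derivatives of these, are $O(1/\eps)$. Hence
$$\|P_y^k\M_yP_y^l\|\le C\eps^{-3(k+l)},\qquad\|P_y^k\nabla_yP_y^l\|\le C\eps^{-2-3(k+l)} .$$
Together with the Leibniz rule, this proves (2) for $w_x\nabla_x$. In $\M^*Q\M$, the operators $P_y$ with $y\in S$ are absorbed by $\M$ and $\M^*$. Those with $y\notin S$ commute with $\M$ and $\mathsf T_\tau$, and only differentiate $a$. Finally, in the variables of $D$, the operator $e\,\E_D$ is the rank one operator built from $e$ and $1$. A product of $k$ operators $P_y$ maps these vectors to vectors of norm $O(\eps^{-k})$. This proves (2).

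Since $A_\lambda$ commutes with $\Delta$, the left hand side of (\ref{flux}) equals $\sum_{x\in D}\langle\varphi(x),i[A_\lambda,v_x]\varphi(x)\rangle$. The terms containing $e$ have norm $O(\eps)$, and the others commute with $v_x$ unless $x\in S$. For $x\in S$ we use $i[\im O,v_x]=\re[O,v_x]$. We have $i[P_x,v_x]=\beta_xb_x$, and
$$[w_x\nabla_x,v_x]F=w_x\int j(\xi)\,\frac{\tanh(u_x+\xi)-\tanh u_x}\xi\,F(u+\xi1_x)\,d\xi .$$
The difference quotient is $b_x(1+O(h))$, and $w_xb_x\le C$. By Cauchy--Schwarz, the quadratic form of the last operator is at most $\E[w_xb_x|F|^2]+Ch\|F\|^2$ in absolute value. As $c_\lambda\beta_x-w_x=q$, the sum over $S$ in $\widetilde A_\lambda$ contributes at least
$$\E[q\,g_S]-Ch\|\varphi\|_D^2=\int_s^{s'}\Gamma(\tau)\,d\tau-Ch\|\varphi\|_D^2 .$$
Next, $\|[\M,v_x]\|\le Ch$ and $\|Q\|\le C/\eps$, so
$$i[\M^*Q\M,v_x]=\re\big(\M^*\mathsf T_s^*\,a\,(v_x\sh{s'}-v_x\sh s)\,\mathsf T_{s'}\M\big)+O(\eps).$$
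This operator is bounded because $ab_x\le C$, and its sum over $x$ produces $\re W$. This proves (3). Part (4) follows from (\ref{tanh}), Cauchy--Schwarz and (\ref{jensen}), since $\Gamma(\tau)\le C\|\varphi\|_D^2$.
\end{proof}

\section{A positive commutator in the random variables}

In this section we combine loops into an operator whose commutator with $H$ is positive (Proposition \ref{mourre_prop} below). Fix an integer $m\ge8$, assume $L\ge4m$, and let $D(x)=\{y\in\Lambda:|y-x|_\infty\le4m\}$.

Positivity will fail only where $m$ nearby potentials are all within $O(\eps)$ of $\pm1$. To mark such places, fix a smooth $\vartheta$ with $1_{[0,\infty)}\le\vartheta\le1_{[-1,\infty)}$, and put
$$\Theta_x=\sum_{S\subset D(x),\,|S|=m}\ \prod_{y\in S}\vartheta\Big(|u_y|-\tfrac12\log\tfrac1\eps\Big),\qquad(\Theta\varphi)(x)=\Theta_x\varphi(x).$$
The function $\Theta_x$ and all its derivatives are bounded, and
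\begin{equation}\label{bad_prob}
\PP(\Theta_x\ne0)\le C\eps^m .
\end{equation}

\begin{defin}
A \emph{superposition of loops in $D$} is an operator $A=\int A_\lambda\,d\pi(\lambda)$, where $\pi$ is a positive measure of bounded mass on loops $(D,S,s,s',a)$ with uniformly bounded constants. For two real functionals of $\varphi$, we write $\mathcal Q_1\preceq_D\mathcal Q_2$ if there are such an $A$ and a constant $C$ for which
$$\mathcal Q_1\le\mathcal Q_2+\langle\varphi,i[A,H]\varphi\rangle+C\mathcal R_D$$
for all $\varphi$ and all $|E|\le E_0$, where
$$\mathcal R_D=\|\varphi\|_D\|(H-E)\varphi\|_D+\|(H-E)\varphi\|_D^2+\|\Theta^{1/2}\varphi\|_D^2+\eps\|\varphi\|_D^2 .$$
\end{defin}

The relation $\preceq_D$ is transitive, and is preserved by sums and by positive integrals of uniform families. In this notation, (\ref{flux}) says that $\int_s^{s'}\Gamma\preceq_D|W|$. In the next two lemmas, the constants $C_1,\dots,C_6$ depend only on $d,\gamma,\rho$ and $m$. Other constants, including those hidden in $\preceq_D$, may also depend on the size of $D$.

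The gain $\Gamma$ carries the factor $b_x$, which vanishes at the ends of the support of $\rho$. Our first lemma removes this factor.

\begin{lem}\label{corner_lem}
Let $D\supset D(x)$, and let $\alpha$ be a bounded tempered function of the variables in $D\setminus D(x)$. Then
$$\E\big[\alpha|\varphi(x)|^2\big]\preceq_DC_1\,\E\big[\alpha\,g_{D(x)}\big].$$
\end{lem}

\begin{proof}
For $S\subset D(x)$ with $|S|=m$, let $\kappa_S^\pm=(\eps+\sum_{y\in S}e^{\mp2u_y})^{-1}$. We first claim that, pointwise in $u$,
\begin{equation}\label{UC}
|\varphi(x)|^2\le C_2\sum_{S,\pm}\kappa_S^\pm g_S+C_2\sum_{y\in D(x)}|((H-E)\varphi)(y)|^2+\Theta_x|\varphi(x)|^2 .
\end{equation}
We use the standard cone argument (see, e.g., \cite{LZ}). Choose a coordinate vector $\mathbf e$, with either sign, such that $x\cdot\mathbf e\le0$. If $y,y+\mathbf e\in\Lambda$, we can solve the formula for $((H-E)\varphi)(y+\mathbf e)$ for $\varphi(y)$. This yields a site $y'\in\Lambda$ with $|y'-y|_\infty\le2$ and $y'\cdot\mathbf e>y\cdot\mathbf e$, such that
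$$|\varphi(y)|\le C|\varphi(y')|+C|((H-E)\varphi)(y+\mathbf e)| .$$
Iterating from $x$, we find $2m$ distinct sites $y\in D(x)$, each of which satisfies
$$|\varphi(x)|^2\le C|\varphi(y)|^2+C\sum_{y''\in D(x)}|((H-E)\varphi)(y'')|^2 .$$
Among them choose a set $S$ of $m$ sites on which $u_y$ has the same sign $\pm$. If $\Theta_x\ge1$, then (\ref{UC}) is trivial. Otherwise $\sum_Se^{-2|u_y|}\ge\eps$, so $\kappa_S^\pm\sum_Sb_y\ge\frac12$, and $\min_S|\varphi|^2\le2\kappa_S^\pm g_S$. This proves (\ref{UC}).

Choose $u_*$ such that $\pm(\log r)'(u)\le-1$ whenever $\pm u\ge u_*-1$. It remains to show that
\begin{equation}\label{hardy}
\E\big[\alpha\kappa_S^\pm g_S\big]\preceq_D7e^{2u_*}\,\E[\alpha\,g_S].
\end{equation}
For the sign $+$, use the loops $(D,S,0,\ell,\alpha\kappa_S^+)$ with the measure $(2-\ell)\,d\ell$ on $(0,2)$. They are admissible because $b_y\le4e^{-2u_y}$. By Proposition \ref{loop_prop},
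\begin{align*}
\frac12\int_0^2(2-\tau)^2\Gamma(\tau)\,d\tau&\preceq_D\int_0^2(2-\ell)\sinh\ell\,\sqrt{\Gamma(0)\Gamma(\ell)}\,d\ell\\
&\le\frac14\int_0^2(2-\ell)^2\Gamma(\ell)\,d\ell+6\Gamma(0),
\end{align*}
as $\int_0^2\sinh^2\ell\,d\ell<6$. Thus $\frac14\int_0^1\Gamma\preceq_D6\Gamma(0)$.

Now $\Gamma(\tau)=\E[\alpha\,(\kappa_S^+)\sh{-\tau}J^S_\tau\,g_S]$. On the event $\{\min_Su_y\ge u_*\}$, and for $0\le\tau\le1$, we have $(\kappa_S^+)\sh{-\tau}J^S_\tau\ge e^{(m-2)\tau}\kappa_S^+$. Off this event, $\kappa_S^+\le e^{2u_*}$. Since $\frac14\int_0^1e^{6\tau}d\tau>7$, we obtain
$$\frac14\int_0^1\Gamma(\tau)\,d\tau\ge7\Gamma(0)-7e^{2u_*}\E[\alpha\,g_S],$$
and (\ref{hardy}) follows. For the sign $-$, use the loops $(D,S,-\ell,0,\alpha\kappa_S^-)$ in the same way.
\end{proof}

Next we compare the bulk of a large block with its boundary. For $y\in\Z^d$ and an integer $R>4m+2$, let $B_k=(y+\Lambda_{R-k})\cap\Lambda$, and put
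$$B=B_0,\qquad B^\circ=B_{4m},\qquad B'=B_{4m+1},\qquad\partial B=B\setminus B_{4m+2}.$$

\begin{lem}\label{block_lem}
We have $\|\varphi\|_{B^\circ}^2\preceq_BC_3\|\varphi\|_{\partial B}^2$, where $C_3$ does not depend on $R$.
\end{lem}

\begin{proof}
We may assume $B^\circ\ne\emptyset$. Below, shifts are taken with $S=B$, and $\Gamma(\tau)=\E\,g_B\sh\tau$.

For $x\in B^\circ$ we have $D(x)\subset B$. For $|\tau|\le2$, the ratio of $J^B_\tau$ to $\alpha=J_\tau^{B\setminus D(x)}$ is bounded above and below independently of $R$. Applying Lemma \ref{corner_lem} with this $\alpha$, and summing over $x$, we get
\begin{equation}\label{step1}
\|\varphi\sh\tau\|_{B^\circ}^2\preceq_BC_4\Gamma(\tau),\qquad|\tau|\le2 .
\end{equation}

Now consider the loops $(B,B,0,\ell,1)$. We estimate $W$ using Green's identity, in the form
$$H\sh\ell-H=1_{B\setminus B'}(H\sh\ell-H)+\gamma[\Delta,1_{B'}]+1_{B'}(H\sh\ell-E)-(H-E)1_{B'} .$$
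For the first term we use (\ref{tanh}). The second has nonzero entries only between sites of $B^\circ\cap\partial B$. The last two contribute at most $C\mathcal R_B$, since
$$\|(H-E)\M\varphi\|_B\le C\|(H-E)\varphi\|_B+Ch\|\varphi\|_B .$$
Using (\ref{jensen}) to remove $\M$, we obtain
$$|W|\le C_5\|\varphi\|_{\partial B}\Big(\Gamma(\ell)+\|\varphi\sh\ell\|_{B^\circ}^2\Big)^{1/2}+C\mathcal R_B .$$
Integrate (\ref{flux}) against $(2-\ell)\,d\ell$ on $(0,2)$, and then apply (\ref{step1}):
\begin{align*}
\frac12\int_0^2(2-\tau)^2\Gamma(\tau)\,d\tau
&\preceq_B\int_0^2(2-\ell)^2\,\frac{\Gamma(\ell)+\|\varphi\sh\ell\|_{B^\circ}^2}{4(1+C_4)}\,d\ell+C_6\|\varphi\|_{\partial B}^2\\
&\preceq_B\frac14\int_0^2(2-\ell)^2\Gamma(\ell)\,d\ell+C_6\|\varphi\|_{\partial B}^2 .
\end{align*}
The loops $(B,B,-\ell,0,1)$ give the same bound for negative $\tau$. Hence
\begin{equation}\label{step2}
\int_{-1}^1\Gamma(\tau)\,d\tau\preceq_B8C_6\|\varphi\|_{\partial B}^2 .
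\end{equation}

For large $R$ the shifted laws are nearly singular with respect to $\PP$, so (\ref{step2}) does not yet control $\Gamma(0)$. Choose $\ell_0=\ell_0(R)\in(0,1)$ such that $J^B_\tau\ge\frac12$ for $|\tau|\le\ell_0$. Use the loops $(B,B,-\ell,\ell,1)$ with the measure $d\ell/\sinh^2\ell$ on $(\ell_0,1)$. Parts (3) and (4) of Proposition \ref{loop_prop} give
$$\int_{-1}^1\big(\coth\max(|\tau|,\ell_0)-\coth1\big)\Gamma(\tau)\,d\tau\preceq_B\int_{\ell_0}^1\coth\ell\,\big(\Gamma(\ell)+\Gamma(-\ell)\big)\,d\ell .$$
After cancellation, and since $\ell_0\coth\ell_0\ge1$, this becomes
$$\Gamma(0)\le\coth\ell_0\int_{-\ell_0}^{\ell_0}\Gamma(\tau)\,d\tau\preceq_B\coth1\int_{-1}^1\Gamma(\tau)\,d\tau .$$
The lemma follows by combining this with (\ref{step2}), and with (\ref{step1}) at $\tau=0$.
\end{proof}

\begin{propos}\label{mourre_prop}
For every $m\ge8$, $L\ge4m$ and sufficiently small $\eps$, there is a self-adjoint operator $A$ on $L^2(\PP)$ with the following properties. The constants may depend on $m$, but not on $L$ or $\eps$.
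\begin{enumerate}
\item $A1=0$, and for $F\in C^1([-1,1]^\Lambda)$,
\begin{gather*}
|\langle F,AF\rangle|\le C\sum_{x\in\Lambda}\|\V_xF\|^2,\\
\|AF\|\le C\eps^{-3}|\Lambda|\Big(\sup|F|+\max_x\sup|\partial F/\partial v_x|\Big).
\end{gather*}
\item $\|[A,H]\|\le C$, and $\|\ad_A^kH\|+\|\ad_A^k\Theta\|\le C_k\eps^{-3k}$ for all $k\ge0$.
\item $i[A,H]+C\Theta+C(H-E)^2\ge1$ for all $E\in\R$.
\end{enumerate}
\end{propos}

\begin{proof}
Sum Lemma \ref{block_lem} over $y\in\Z^d$, and let $A$ be the sum of the corresponding superpositions. Every site of $\Lambda$ lies in $(2R-8m+1)^d$ of the sets $B^\circ$, and in $O(R^{d-1})$ of the sets $\partial B$. We can therefore fix $R$ so that
$$3\|\varphi\|^2\le\langle\varphi,i[A,H]\varphi\rangle+C\mathcal R_\Lambda .$$
For small $\eps$, this gives (3) when $|E|\le E_0$.

Each site belongs to boundedly many blocks. Hence (1) and the bound on $[A,H]$ follow from Proposition \ref{loop_prop}. That bound also gives (3) for $|E|>E_0$, where $(H-E)^2\ge1$.

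We have $A=\sum_yc_yP_y+\int A_\lambda'\,d\pi(\lambda)$ with $0\le c_y\le C$. The first sum generates the unitary group induced by the flow of the bounded smooth vector field $\sum_yc_y\beta_y\partial_y$, and the smooth functions of Section 2 form a core for it. The second term is bounded and symmetric. Thus $A$ is self-adjoint.

Finally, $A$ commutes with $\Delta$, so for (2) it suffices to bound $\ad_A^kv_x$ and $\ad_A^k\Theta_x$ uniformly in $x$. Expand them into nested commutators with $k$ operators of the form $P_y$ or $A'_\lambda$. Only operators located within distance $Ck$ of $x$ contribute. By the Leibniz rule and Proposition \ref{loop_prop}(2), each of the $k$ operators costs a factor of at most $C_k\eps^{-3}$.
\end{proof}

\section{A variance bound for linear statistics}

A positive commutator makes $A$ grow linearly under the evolution. We need the following version of the minimal velocity estimate of Hunziker, Sigal and Soffer \cite{HSS}. It allows for large higher commutators and for the exceptional term $\Theta$.

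\begin{thm}\label{velocity_thm}
Let $A$ be self-adjoint, and let $H$ and $\Theta\ge0$ be bounded self-adjoint operators, all of whose iterated commutators with $A$ are bounded. Assume that, for some $M\ge1$,
$$\|[A,H]\|\le C_0,\qquad\|\ad_A^kH\|+\|\ad_A^k\Theta\|\le C_kM^k\quad(k\ge0),$$
and that $i[A,H]+C_0\Theta+C_0(H-E)^2\ge1$ for all $E\in\R$. Let $\psi$ be a unit vector with $A\psi=0$. Then for every $p\in\N$ and $t\ge M^{10}$,
$$\big\|1_{(-\infty,ct]}(A)\,e^{itH}\psi\big\|\le Ct^{-p}+Ct\sup_{0\le s\le t}\|\Theta e^{isH}\psi\| .$$
Here $c>0$ depends only on $C_0$, and $C$ depends only on $p$ and the $C_k$.
\end{thm}

We defer the proof to Section 6.

\begin{proof}[Proof of Theorem \ref{var_thm}]
By (\ref{ES}) we may assume that $T$ is large. Normalize $\|\sigma\|=1$, and put $F=\Tr f(H_L)$ and $p_1=p+d+3$.

Suppose first that $L\le2T^{p_1}$. Let $p_2=2dp_1+p+1$. Take $A$ from Proposition \ref{mourre_prop}, with $\eps=T^{-1/30}$ and $m=30(d+2p_2+2)$. The power series of the exponential shows that, for $s\le4T$, the part of $e^{isH_L}\delta_x$ at distance greater than $CT$ from $x$ has norm at most $e^{-T}$. By (\ref{bad_prob}),
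$$\|\Theta e^{isH_L}(1\otimes\delta_x)\|^2\le CT^d\eps^m+Ce^{-T}\le CT^{-2p_2-2}.$$
Apply Theorem \ref{velocity_thm} with $M=\eps^{-3}=T^{1/10}$ and $\psi=1\otimes\delta_x$. The projection $\Pi=1_{(-\infty,cT]}(A)$ acts only on $L^2(\PP)$, so
$$\|\Pi\,(e^{itH_L})_{xx}\|\le CT^{-p_2},\qquad T\le t\le4T .$$
Hence $\|\Pi F\|\le CT^{-p_2}|\Lambda_L|$. Also $\|AF\|\le CT^2|\Lambda_L|^2$, and
$$cT\,\|(1-\Pi)F\|^2\le\langle F,A(1-\Pi)F\rangle\le\langle F,AF\rangle+\|AF\|\,\|\Pi F\| .$$
By Proposition \ref{mourre_prop}(1),
$$\Var F\le\|F\|^2\le\frac CT\sum_x\|\V_xF\|^2+CT^{1-p_2}|\Lambda_L|^3 .$$
Since $|\Lambda_L|^2\le CT^{2dp_1}$, this is (\ref{var_eq}).

For larger $L$, it suffices to show that for all $L\ge T^{p_1}$ the quantities
$$\frac{\Var F}{|\Lambda_L|}\qquad\text{and}\qquad\frac1{|\Lambda_L|}\sum_x\|\V_xF\|^2$$
are within $CT^{-p}$ of numbers independent of $L$. Indeed, (\ref{var_eq}) then follows from the case $L=\lceil T^{p_1}\rceil$. Let $\widetilde f$ be a Taylor polynomial of $f$, of degree $k\le CT$, which is within $e^{-T}$ of $f$ in $C^1[-E_0,E_0]$. By (\ref{ES}) and (\ref{V_bound}), replacing $f$ by $\widetilde f$ changes both quantities by $O(Te^{-T})$.

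As in \cite{GW}, the entries $\widetilde f(H_L)_{xx}$ and $\widetilde f'(H_L)_{xx}$ depend only on the potential within distance $k$ of $x$. They agree with their infinite volume counterparts when $x\in\Lambda_{L-k}$, and they are bounded by $2$ and $5T$, respectively. Thus the two quantities for $\widetilde f$ differ from their limits by $O(k^{d+1}/L)$ and $O(kT^2/L)$. Both errors are $O(T^{-p})$.
\end{proof}

We now pass to eigenvalue counts. Fix a real even Schwartz function $\Phi$ whose Fourier transform $\widehat\Phi\ge0$ is supported in $\{1<|t|<4\}$, with $\sum_{j\in\Z}\widehat\Phi(2^{-j}t)=1$ for $t\ne0$. Let $\Phi^+$ be its positive frequency part, so that $\Phi=2\re\Phi^+$. Write $\Phi_T(y)=T\Phi(Ty)$, and similarly for $\Phi^+$. Put
$$\mathfrak g(z)=\im z\cdot\E|G'(z)|\le\E\im G(z)\le C .$$

\begin{propos}\label{upper_prop}
For all $L\ge C$, $E\in\R$ and $\eta>0$, we have $\Var N_L(E,\eta)\le C\eta|\Lambda_L|$. Moreover, for every $\delta>0$ there is $C_\delta$ such that, for $\eta\le1$,
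\begin{equation}\label{upper_eq}
\frac{\Var N_L(E,\eta)}{\eta|\Lambda_L|}\le\delta+C_\delta\Big(\eta+\frac1{L\eta}+\int_\R\frac{\mathfrak g(E+s\eta+i\eta)}{1+s^2}\,ds\Big).
\end{equation}
\end{propos}

\begin{proof}
Changing one potential changes $N_L$ by at most $1$, so the Efron--Stein inequality settles the case $\eta\ge1$. Let $\eta\le1$. For $j\in\Z$ with $T_j=2^j/\eta\ge1$, put
$$\phi_j=1_{[-1,1]}*\Phi^+_{2^j},\qquad f_j(y)=\phi_j\Big(\frac{y-E}\eta\Big).$$
The Fourier transform of $f_j$ is supported in $[T_j,4T_j]$, and
$$\|\widehat f_j\|_{L^1}+\|f_j'\|_{L^1}\le C\min(1,2^j).$$
We have $1_{[E-\eta,E+\eta]}=f_{\rm low}+2\re\sum_jf_j$, where $|f_{\rm low}'|\le C\eta$. The series converges boundedly away from $E\pm\eta$, and these two points are almost surely not eigenvalues.

Let $d_j=|\Lambda_L|^{-1}\sum_x\|\V_x\Tr f_j(H_L)\|^2$. By (\ref{V_bound}), $d_j\le C\min(1,4^j)$. Apply (\ref{ES}) to $f_{\rm low}$, and Theorem \ref{var_thm} with $p=4$ to each $f_j$. Since $\sum_j2^jT_j^{-2}\le2\eta$, we get
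\begin{equation}\label{LP}
\frac{\sd N_L(E,\eta)}{\sqrt{\eta|\Lambda_L|}}\le C\sqrt\eta+C\sum_j\sqrt{2^{-j}d_j} .
\end{equation}
The $j$-th term is at most $C2^{-|j|/2}$, which proves the first claim. For (\ref{upper_eq}), it now suffices to bound each fixed $d_j$ by $C_j$ times the expression in parentheses.

We have $(y+i)^{-2}=-\int_0^\infty te^{-t}e^{ity}\,dt$, and $\widehat\phi_j\in C_c^\infty(0,\infty)$. Therefore $\phi_j'=k_j*(\cdot+i)^{-2}$ for a Schwartz function $k_j$. With $z_s=E+s\eta+i\eta$, this gives
$$|f_j'(H_L)_{xx}|\le\int|k_j(s)|\ \eta\,\big|\big((H_L-z_s)^{-2}\big)_{xx}\big|\,ds .$$
Disconnecting $\Lambda_L$ from its complement is a perturbation of $H$ of rank $O(L^{d-1})$. It changes $(H-z_s)^{-2}$ by $O(L^{d-1}\eta^{-2})$ in trace norm. Since $\V_x\Tr f_j(H_L)\le C$, we conclude that
$$d_j\le\frac C{|\Lambda_L|}\sum_x\E|f_j'(H_L)_{xx}|\le C\int|k_j(s)|\Big(\mathfrak g(z_s)+\frac1{L\eta}\Big)ds .\qedhere$$
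\end{proof}

\section{Rigid and non-rigid cases}

Proposition \ref{upper_prop} bounds the number variance by the oscillation of $\mu$ on the same scale. We now prove a bound in the opposite direction, and then deduce the main theorems.

Fix $0<\delta<\frac12$, and let $K=[-1+\delta,1-\delta]$. For a function $F$ of the potential, define
$$[F]_x^2=\int_K\int_K\frac{\big|F|_{v_x=v}-F|_{v_x=v'}\big|^2}{|v-v'|^2}\,dv\,dv',\qquad
\mathcal N(F)^2=\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\E\,[F]_x^2 .$$
Then $\mathcal N$ is a seminorm, and $\mathcal N(\Tr f(H_L))\le2\sup_{|y|\le E_0}|f'(y)|$.

\begin{lem}\label{bernstein_lem}
If $F$ is a polynomial of total degree at most $k$, then
$$\mathcal N(F)^2\le C_\delta\,k\,\frac{\Var F}{|\Lambda_L|}.$$
\end{lem}

\begin{proof}
Consider first one variable. Expand $F=\sum_lc_l\pi_l$ in the orthonormal polynomials of $\rho$, and let $F_j$ be the part with $2^j\le l<2^{j+1}$. Legendre's equation gives $\int(1-v^2)|P'|^2\le l(l+1)\int|P|^2$ on $[-1,1]$, for every polynomial $P$ of degree at most $l$. Hence $\|F_j'\|_{L^2(K)}\le C_\delta2^j\|F_j\|$. For $\xi>0$, Cauchy--Schwarz gives
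\begin{align*}
\int_{K\cap(K-\xi)}|F(v+\xi)-F(v)|^2dv&\le C_\delta\Big(\sum_j\min(1,2^j\xi)\|F_j\|\Big)^2\\
&\le C_\delta\sum_j\min\big((2^j\xi)^{1/2},(2^j\xi)^{3/2}\big)\|F_j\|^2 .
\end{align*}
Integrating against $d\xi/\xi^2$ yields $[F]^2\le C_\delta\sum_ll|c_l|^2$. In general, expand $F$ in the products $\prod_x\pi_{l_x}(v_x)$, apply this bound in each variable, and use $\sum_xl_x\le k$.
\end{proof}

By the rank one formula, $G(z)=(v_0-\Sigma(z))^{-1}$, where $\Sigma$ does not depend on $v_0$, and $\im\Sigma(z)\ge\im z$. For $z=E+i\eta$, put
$$\mathfrak h(z)=\frac{\eta|G'(z)|}{\im G(z)}=\frac{\eta|\Sigma'(z)|}{\im\Sigma(z)}\le1,\qquad
\omega(z)=\int_K\im\frac1{v-\Sigma(z)}\,dv\le\pi .$$
Neither quantity depends on $v_0$. We also need an average of $\chi$ over nearby scales,
$$\overline\chi(E,\eta)=\eta^2+\int_0^\infty\min\Big(\frac s\eta,\frac\eta s\Big)\chi(E,s)\,\frac{ds}s .$$

\begin{propos}\label{lower_prop}
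For $z=E+i\eta$ with $0<\eta\le1$,
$$\E\big[\mathfrak h(z)^2\,1_{\omega(z)>\delta}\big]\le C_\delta\,\overline\chi(E,\eta).$$
\end{propos}

\begin{proof}
Let $f(y)=\eta/(y^2+\eta^2)$ and $F=\Tr f(H_L-E)$. Decompose $f=f_{\rm low}+\sum_Tf_T$, where $T=1,2,4,\dots$ and $f_T=f*\Phi_T$. Since $\widehat f(t)=\pi e^{-\eta|t|}$, we have $|f_{\rm low}'|\le C$ and
$$|f_T'(s)|\le CT^2e^{-\eta T/2}(1+T|s|)^{-4}.$$
Let $F_T=\Tr f_T(H_L-E)$. On $[-E_0,E_0]$, the function $f_T(\cdot-E)$ is within $Ce^{-2T}$ in $C^1$ of a polynomial of degree at most $CT$. By Lemma \ref{bernstein_lem} and (\ref{ES}),
$$\mathcal N(F_T)\le C_\delta\sqrt{T/|\Lambda_L|}\ \sd F_T+C_\delta e^{-T}.$$
As $f_T$ is even, $F_T=-\int_0^\infty f_T'(s)N_L(E,s)\,ds$. We sum over $T$, using
$$\sum_TT^{5/2}e^{-\eta T/2}(1+Ts)^{-4}\le C(\eta+s)^{-5/2}.$$
The uniform bound in Proposition \ref{upper_prop} lets us take the upper limit inside the integral, so
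\begin{equation}\label{N_upper}
\limsup_{L\to\infty}\eta\,\mathcal N(F)\le C_\delta\eta+C_\delta\int_0^\infty\frac{\eta\,s^{3/2}}{(\eta+s)^{5/2}}\sqrt{\chi(E,s)}\,\frac{ds}s\le C_\delta\sqrt{\overline\chi(E,\eta)} .
\end{equation}

Define $\Sigma_x,\mathfrak h_x,\omega_x$ like $\Sigma,\mathfrak h,\omega$, but for $H_L$ and the site $x$. The determinant of $H_L-z$ is $v_x-\Sigma_x(z)$ times a factor independent of $v_x$. Thus, as a function of $v_x$,
$$F=\im\frac{\Sigma_x'(z)}{v_x-\Sigma_x(z)}+\text{const}.$$
The double integral defining $[F]_x$ is invariant under affine substitutions. Substitute $v=\re\Sigma_x+\xi\im\Sigma_x$. Up to an additive constant, $\eta F$ becomes $\mathfrak h_x\im\big(e^{i\phi}/(\xi-i)\big)$ for some real $\phi$, and $K$ becomes an interval of measure $\omega_x$ with respect to $d\xi/(1+\xi^2)$.

If $\omega_x>\delta$, this interval contains a subinterval of $[-4/\delta,4/\delta]$ of length $\delta/2$. The function $\im\big(e^{i\phi}/(\xi-i)\big)$ is constant on no interval. By compactness in $\phi$ and in the position of the subinterval,
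$$\mathfrak h_x1_{\omega_x>\delta}\le C_\delta\,\eta\,[F]_x .$$
By strong resolvent convergence, $(\mathfrak h_x,\omega_x)$ converges in law to $(\mathfrak h,\omega)$ as the distance from $x$ to the complement of $\Lambda_L$ tends to infinity. The claim now follows from (\ref{N_upper}) and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Tile a much larger cube by translates of $\Lambda_L$, and cut the bonds between them. The rank inequality shows that
$$\E N_L(E,\eta)=|\Lambda_L|\int_{E-\eta}^{E+\eta}n(y)\,dy+O(L^{d-1}).$$
This gives the first limit in (\ref{main_eq}) at every Lebesgue point of $n$.

Write $d\mu=w(y)\,dy+d\mu_s$, with $\mu_s$ singular and $w$ jointly measurable. Then $\E\mu_s$ has a density $n_s\le n$, and $n_s=0$ almost everywhere on $I$. Since $\int_\R(y-z)^{-2}dy=0$, we may subtract $w(E)\,dy$ from $d\mu$ in the integral representing $G'(z)$. For $z=E+s\eta+i\eta$, this gives
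$$\mathfrak g(z)\le\int_\R\frac\eta{|y-z|^2}\Big(\E|w(y)-w(E)|+n_s(y)\Big)dy .$$
The map $y\mapsto w(y)\in L^1(\PP)$ is essentially bounded and measurable. Almost every $E\in I$ is a Lebesgue point of this map and of $n_s$, with $n_s(E)=0$. At such a point, $\mathfrak g(E+s\eta+i\eta)\to0$ as $\eta\to0$, for every $s$. Since $\mathfrak g$ is bounded, the integral in (\ref{upper_eq}) tends to zero. As $\delta$ is arbitrary, the second limit in (\ref{main_eq}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse_thm}]
By Proposition \ref{upper_prop}, $\chi$ is bounded. Hence if $\chi(\cdot,\eta)\to0$ in $L^1_{\rm loc}(I)$, the same holds for $\overline\chi$. Likewise, the integral condition in (3) passes to $\overline\chi$ on compact subsets of $I$.

If $\mathfrak g(\cdot+i\eta)\to0$ in $L^1_{\rm loc}(I)$, then so does $\chi(\cdot,\eta)$, by (\ref{upper_eq}). Conversely, $\mathfrak g=\E[\mathfrak h\im G]$. Integrating first over $v_0$, and using Proposition \ref{lower_prop}, we get
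$$\mathfrak g\le\E\big[1_{v_0\notin K}\im G\big]+C\,\E[\mathfrak h\,\omega]\le\E\big[1_{v_0\notin K}\im G\big]+C\delta+C_\delta\sqrt{\overline\chi}.$$
The integral of the first term over $E\in\R$ is $\pi\PP(v_0\notin K)\le C\delta$. Letting $\eta\to0$ and then $\delta\to0$ proves (1).

For (2) and (3) we estimate the entropy of $\mu$. Let $\Psi$ be a smooth convex function on $[0,\infty)$ which vanishes on $[0,2/\delta]$ and satisfies $\Psi''(y)\le1/y$, with equality for large $y$. Put
$$\Xi(z)=\E\big[1_{|v_0|\le1-2\delta}\,\Psi(\im G(z))\big].$$
Since $\im G\le1/\eta$ and $\E\im G\le C$, we have $0\le\Xi\le C_\delta\log(2/\eta)$ for $\eta\le1$.

If $|v_0|\le1-2\delta$ and $\im G>2/\delta$, then $|v_0-\Sigma|<\delta/2$. In that case $K$ contains the interval with center $\re\Sigma$ and radius $\im\Sigma$, so $\omega\ge\pi/2>\delta$. The Laplacian of $\Psi(\im G)$ is $\Psi''(\im G)|G'|^2$. Therefore, by Proposition \ref{lower_prop},
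$$(\partial_E^2+\partial_\eta^2)\,\Xi\le\eta^{-2}\,\E\big[1_{\omega>\delta}\,\mathfrak h^2\im G\big]\le C_\delta\,\eta^{-2}\,\overline\chi(E,\eta).$$
Let $I'\subset I$ be a compact interval, and let $0\le\zeta\in C_c^\infty(I)$ equal $1$ near $I'$. Put $\mathcal S(\eta)=\int\zeta(E)\,\Xi(E+i\eta)\,dE$. Integration by parts in $E$ gives
$$\mathcal S''(\eta)\le C\eta^{-2}\int\zeta\,\overline\chi\,dE+C\log(2/\eta),$$
with $C$ depending on $\delta$ and $\zeta$. By Taylor's formula at $\eta=1$,
\begin{equation}\label{entropy}
\mathcal S(\eta)\le C+C\int_\eta^1\int\zeta(E)\,\overline\chi(E,y)\,dE\,\frac{dy}y .
\end{equation}

Under the hypothesis of (3), $\mathcal S$ is bounded. By Fatou's lemma, almost surely on $\{|v_0|\le1-2\delta\}$ the integrals $\int\zeta\,\Psi(\im G(E+i\eta))\,dE$ are bounded along a sequence $\eta\to0$. Along this sequence, the functions $\im G(\cdot+i\eta)$ are uniformly integrable near $I'$. They converge weakly to $\pi\mu$, so $\mu$ is absolutely continuous on $I'$.

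Under the hypothesis of (2), (\ref{entropy}) gives $\mathcal S(\eta)=o(\log(1/\eta))$. Hence, almost surely on the same event,
\begin{equation}\label{small_entropy}
\liminf_{\eta\to0}\frac1{\log(1/\eta)}\int\zeta\,\Psi(\im G(E+i\eta))\,dE=0 .
\end{equation}
Let $X\subset I'$ be compact, with upper box dimension less than $1$. For small $\eta$, its $\eta$-neighborhood has measure at most $\eta^c$ for some $c>0$. The integral of $\im G(\cdot+i\eta)$ over this neighborhood is at least $\frac\pi2\mu(X)$. If $\mu(X)>0$, Jensen's inequality contradicts (\ref{small_entropy}), because $\Psi(y)\sim y\log y$. Every subset of $I'$ of packing dimension less than $1$ is covered by countably many such sets $X$, and so is $\mu$-null.

Finally, let $\delta\to0$, and let $I'$ exhaust $I$. By translation invariance, the conclusions hold for the spectral measures of all the vectors $\delta_x$. This proves (2) and (3).
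\end{proof}

\section{Appendix - Proof of Theorem \ref{velocity_thm}}

We first convert the commutator estimate into a statement about a bounded time interval. This is the usual passage from a resolvent estimate to observability (compare \cite{BZ}).

\begin{lem}\label{average_lem}
Let $Y=i[A,H]+C_0\Theta$. There is $t_*$, depending only on $C_0$, such that $\int_0^{t_0}e^{-isH}Ye^{isH}ds\ge1$ for all $t_0\ge t_*$.
\end{lem}

\begin{proof}
Let $\zeta(s)=\max(0,\min(1,s,t_0-s))$, and let $\phi(s)=\zeta(s)e^{isH}\varphi$ for a unit vector $\varphi$. Apply the hypothesis $Y+C_0(H-E)^2\ge1$ to the Fourier transform $\widehat\phi(E)$, and integrate over $E$. Since $(H+i\partial_s)\phi=i\zeta'e^{isH}\varphi$, Plancherel's theorem gives
$$\int\langle\phi,Y\phi\rangle\,ds\ge\int\zeta^2-C_0\int(\zeta')^2\ge t_0-2-2C_0 .$$
Replacing $\zeta$ by $1_{[0,t_0]}$ changes the left hand side by at most $2\|Y\|\le2C_0+2C_0^2$.
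\end{proof}

We also use the standard commutator expansion. If $f'$ is a Schwartz function, then uniformly in $\theta>0$ and $a\in\R$,
\begin{equation}\label{expansion}
f(\theta A+a)\,B=\sum_{k<l}\frac{\theta^k}{k!}(\ad_A^kB)\,f^{(k)}(\theta A+a)+O\big(\theta^l\|\ad_A^lB\|\big).
\end{equation}
To see this, write $f(y)=f(0)+\frac1{2\pi}\int\widehat{f'}(s)\,\frac{e^{isy}-1}{is}\,ds$, and apply Taylor's formula to $e^{is\theta A}Be^{-is\theta A}$.

\begin{proof}[Proof of Theorem \ref{velocity_thm}]
We may assume that $t$ is large. Write $t=Nt_0$, with $N\in\N$ and $t_*\le t_0\le2t_*$. Put $U=e^{it_0H}$, and
$$Y_0=U^*[A,U]=\int_0^{t_0}e^{-isH}i[A,H]e^{isH}ds,\qquad Z=C_0\int_0^{t_0}e^{-isH}\Theta e^{isH}ds .$$
Then $Z\ge0$, and $Y_0+Z\ge1$ by Lemma \ref{average_lem}. Duhamel's formula gives
$$\|\ad_A^kU\|+\|\ad_A^kZ\|\le CM^k,\qquad\|Y_0\|\le C,\qquad\|[A,Y_0]\|\le CM^2 .$$

Let $\theta=t^{-2/3}$, and consider the weakly damped step $\widetilde U=U(1-\theta Z)$. It is a contraction, so
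\begin{equation}\label{damping}
\|\widetilde U^N\psi-e^{itH}\psi\|\le\theta\sum_{j<N}\|ZU^j\psi\|\le Ct\sup_{0\le s\le t}\|\Theta e^{isH}\psi\| .
\end{equation}

Let $f(y)=(1+e^y)^{-1}$ and $F_j=f\big(\theta(A-j+N/2)\big)$. We have $f'=-f(1-f)$ and $|f^{(k)}|\le C_kf$. In particular,
$$f(y-\theta)=f(y)\big(1+\theta(1-f(y))+O(\theta^2)\big).$$
Also $[A,\widetilde U]=UY_0+O(\theta M)$. By (\ref{expansion}), for every $l\ge2$,
$$F_{j+1}\widetilde U=U\big(1-\theta B_j+O(\theta^2M^2)\big)F_j+O\big((\theta M)^l\big),$$
where
$$B_j=Z+(Y_0-1)(1-F_j)=(Y_0+Z-1)(1-F_j)+ZF_j .$$

The functions $\sqrt f$ and $\sqrt{1-f}$ have Schwartz derivatives. Using (\ref{expansion}) with $l=1$, we get
$$B_j=\sqrt{1-F_j}\,(Y_0+Z-1)\sqrt{1-F_j}+\sqrt{F_j}\,Z\sqrt{F_j}+O(\theta M^2).$$
The first two terms are nonnegative and bounded, so $\|1-\theta B_j\|\le1+C\theta^2M^2$. Consequently,
$$\|F_{j+1}\widetilde U^{j+1}\psi\|\le(1+C\theta^2M^2)\,\|F_j\widetilde U^j\psi\|+C(\theta M)^l .$$

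Since $M\le t^{1/10}$, we have $N\theta^2M^2\le1$ and $\theta M\le t^{-1/2}$. Since $A\psi=0$, we have $\|F_0\psi\|\le e^{-\theta N/2}$. Iterating with $l=2p+2$ gives $\|F_N\widetilde U^N\psi\|\le Ct^{-p}$. Finally, $F_N\ge\frac12$ on the spectral subspace $\{A\le N/2\}$, and $N/2\ge t/(4t_*)$. Together with (\ref{damping}), this proves the theorem with $c=1/(4t_*)$.
\end{proof}

\end{document}
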